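\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bi-Lipschitz Homogeneous Continua]{Bi-Lipschitz homogeneous continua and the existence of arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondegenerate bi-Lipschitz homogeneous continuum in the plane is a quasicircle. We also prove that, in a bi-Lipschitz homogeneous compact metric space of finite Hausdorff dimension, every sufficiently small continuum is a Hausdorff limit of paths. In particular, no embedding of the pseudo-arc in a Euclidean space is bi-Lipschitz homogeneous.
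\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Knaster and Kuratowski \cite{KK} asked whether a nondegenerate homogeneous continuum in the plane must be a Jordan curve. It need not be: the pseudo-arc \cite{Bing48} and the circle of pseudo-arcs \cite{BJ} are homogeneous, and Hoehn and Oversteegen \cite{HO} proved that these are the only exceptions. The bi-Lipschitz theory has developed under the standing assumption that the set is a curve (see \cite{GH}, \cite{HM}, \cite{FH}). Its central planar result is Bishop's theorem \cite{Bishop} that a bi-Lipschitz homogeneous Jordan curve in $\R^2$ is a quasicircle. This leaves the bi-Lipschitz form of the Knaster--Kuratowski problem: \emph{must a nondegenerate bi-Lipschitz homogeneous plane continuum be a Jordan curve?} As far as we know the question is due to Bishop and has not been answered. We show that the answer is yes. The reason is not planar. Bi-Lipschitz homogeneity forces the existence of arcs in every continuum of finite Hausdorff dimension.

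Our method resembles an argument in Freeman's work on bi-Lipschitz parameterizations \cite{Freeman}. To show that a quasihomogeneous parameterization of an Ahlfors $n$-regular space by $\R^n$ is bi-Lipschitz, he takes one cube that behaves exceptionally, uses homogeneity to reproduce that behavior at every location, and counts until the size of the space is contradicted. Our argument concerns connectivity. The exceptional object here is a pair of nearby points which lie in a common continuum but cannot be joined, even approximately, by a much smaller one. Homogeneity moves such pairs, coming from many different sizes of continua, into a single ball. There they give more separated points than the dimension allows.

Section~\ref{S:main} states the results and Section~\ref{S:prelims} fixes terminology. The counting argument occupies Section~\ref{S:count}. We build paths and prove Theorem~\ref{T:paths} in Section~\ref{S:paths}, and we prove Theorem~\ref{T:plane} in Section~\ref{S:plane}. Section~\ref{S:remains} contains the remaining proofs and an example.

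\section{Main Results}\label{S:main}

\begin{theorem}\label{T:plane}
For a nondegenerate continuum $X\subset\R^2$, the following conditions are equivalent.
\begin{itemize}
  \item[$(a)$] $X$ is bi-Lipschitz homogeneous.
  \item[$(b)$] A uniformly bi-Lipschitz group acts transitively on $X$.
  \item[$(c)$] $X$ is the image of $\Sph^1$ under a quasihomogeneous homeomorphism.
\end{itemize}
In particular, each of them implies that $X$ is a quasicircle.
\end{theorem}

When $X$ is assumed to be a Jordan curve, this is the work of Herron and Mayer \cite{HM} and Bishop \cite{Bishop}. The new assertion is that $(a)$ makes $X$ a Jordan curve. MacManus, N\"akki, and Palka \cite{MNP} obtained quasicircles from homogeneity under quasiconformal maps of the whole sphere. Their result does not apply here, since the maps in $(a)$ are defined only on $X$ and are not assumed to extend.

Connectedness can be dropped as follows.

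\begin{corollary}\label{C:compact}
A bi-Lipschitz homogeneous compact set $X\subset\R^2$ is either totally disconnected, or homeomorphic to $\Sph^1\times Z$ with $Z$ a finite set or a Cantor set. In the second case the components of $X$ are mutually bi-Lipschitz equivalent quasicircles.
\end{corollary}

Theorem~\ref{T:plane} rests on the next result, which involves no ambient space.

\begin{theorem}\label{T:paths}
Let $X$ be a complete, uniformly bi-Lipschitz homogeneous metric space of finite Hausdorff dimension. There exists $R_0>0$ with the following property. If $K\subset X$ is a continuum with $\diam(K)\leq R_0$, if $x\in K$, and if $\eta>0$, then there is a path $\gamma:[0,1]\to X$ with $\gamma(0)=x$ whose image is at Hausdorff distance less than $\eta$ from $K$.
\end{theorem}

For compact $X$ uniformity is automatic (Lemma~\ref{L:uniform}). No group is assumed. If a uniformly bi-Lipschitz group does act transitively on a continuum, one can pass to an invariant distance as in \cite{Freeman} and obtain arcs from the structure theory of compact groups (compare \cite{Prajs}). That route is closed to us, because distortion accumulates under composition.

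Theorem~\ref{T:paths} excludes much of the topological theory of homogeneous continua from the bi-Lipschitz category.

\begin{corollary}\label{C:topology}
Let $X$ be a nondegenerate bi-Lipschitz homogeneous continuum of finite Hausdorff dimension, for instance one contained in $\R^n$.
\begin{itemize}
  \item[$(a)$] Every point of $X$ lies on an arc. Thus $X$ is not hereditarily indecomposable.
  \item[$(b)$] $X$ is not tree-like.
  \item[$(c)$] If $X$ is circle-like, then it is a circle or a solenoid.
  \item[$(d)$] $X$ is not homeomorphic to a product $P\times Y$ in which $P$ is a nondegenerate continuum containing no arc.
\end{itemize}
\end{corollary}

The dimension hypothesis cannot be removed, since every homogeneous continuum carries some bi-Lipschitz homogeneous distance (Example~\ref{X:remetrize}). Nor can one conclude that $X$ is path connected or locally connected. The dyadic solenoid $(\R\times\Z_2)/\Z$ has a translation invariant doubling distance, so by Assouad's theorem \cite{Assouad} it has a bi-Lipschitz homogeneous copy in some $\R^n$.

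Freeman and Le Donne \cite{FLD} described homogeneous spaces that admit a quasi-inversion, under the assumption that the space contains a nondegenerate curve. For proper spaces, connectedness is enough.

\begin{corollary}\label{C:invert}
Let $X$ be an unbounded, proper, connected metric space that is uniformly bi-Lipschitz homogeneous and quasi-invertible. Then $X$ is path connected, locally path connected, and Ahlfors regular. If $X$ has a cut point, it is bi-Lipschitz equivalent to $(\R,|\cdot|^\alpha)$ for some $\alpha\in(0,1]$. Otherwise it is linearly locally connected.
\end{corollary}

Our argument needs maps that preserve scales up to a bounded factor, and Theorem~\ref{T:paths} concerns only small continua. We do not know the answer to either of the following.

\begin{question}
Can the pseudo-arc be uniformly quasisymmetrically homogeneous in a doubling distance? In a bi-Lipschitz homogeneous continuum of finite Hausdorff dimension, must the path components be dense?
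\end{question}

\section{Preliminaries}\label{S:prelims}

All metric spaces are nonempty, and $\overline B(x;r)$ denotes a closed ball. A map $f$ is \textit{$L$-bi-Lipschitz} if it changes each distance by a factor in $[1/L,L]$. A space $X$ is \textit{bi-Lipschitz homogeneous} if any point can be sent to any other by a bi-Lipschitz homeomorphism of $X$ onto itself. If one constant $L$ serves for all pairs of points, we call $X$ \textit{$L$-bi-Lipschitz homogeneous}, or \textit{uniformly bi-Lipschitz homogeneous}.

A homeomorphism $h:(Y,d_Y)\to (X,d)$ is \textit{quasihomogeneous} if there is a homeomorphism $\theta$ of $[0,\infty)$ such that
\[
\frac{d(h(a),h(b))}{d(h(a'),h(b'))}\leq\theta\left(\frac{d_Y(a,b)}{d_Y(a',b')}\right)\qquad\text{whenever } a'\neq b'.
\]

A \textit{continuum} is a nonempty compact connected metric space. It is \textit{nondegenerate} if it has more than one point. An \textit{$\eps$-chain} is a finite sequence in which consecutive points are at distance at most $\eps$. We use three standard facts (see \cite{Nadler}, which also defines the terms in Corollary~\ref{C:topology}).
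\begin{enumerate}
\item Any two points of a continuum are joined in it by an $\eps$-chain, for every $\eps>0$.
\item Every point of a nondegenerate continuum lies in nondegenerate subcontinua of arbitrarily small diameter.
\item The image of a nonconstant path contains an arc through its initial point.
\end{enumerate}

For $x\in X$ and $r>0$, let $C(x;r)$ be the union of all continua in $X$ that contain $x$ and have diameter at most $r$. These sets play the role of balls for the inner diameter distance used in \cite{FH}. They increase with $r$. If $f$ is an $L$-bi-Lipschitz homeomorphism of $X$, then
\begin{equation}\label{E:transport}
f(C(x;r))\subset C(f(x);Lr).
\end{equation}

The following Baire category argument is well known (compare \cite{MNP}, \cite{Bishop}).

\begin{lemma}\label{L:uniform}
A compact bi-Lipschitz homogeneous space $X$ is uniformly bi-Lipschitz homogeneous.
\end{lemma}

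\begin{proof}
Fix $x_0\in X$. For each positive integer $m$, let $A_m$ be the set of images of $x_0$ under $m$-bi-Lipschitz homeomorphisms of $X$. These sets cover $X$, and they are closed by the Arzel\`a--Ascoli theorem. Hence some $A_m$ contains a nonempty open set $U$. By homogeneity and compactness, $X=g_1(U)\cup\dots\cup g_k(U)$ for finitely many bi-Lipschitz homeomorphisms $g_i$. If $M$ bounds their constants, then every point is the image of $x_0$ under an $mM$-bi-Lipschitz homeomorphism. Thus $X$ is $(mM)^2$-bi-Lipschitz homogeneous.
\end{proof}

\section{Small Continua and Hausdorff Dimension}\label{S:count}

We first record a form of the mass distribution principle.

\begin{lemma}\label{L:dimension}
Let $X$ be complete, let $0<\lambda\leq1/2$ and $\delta_0>0$, and let $J\geq2$ be an integer. Assume that for every $x\in X$ and every $0<\delta\leq\delta_0$, the ball $\overline B(x;\delta/2)$ contains $J$ points at mutual distance at least $3\lambda\delta$. Then the Hausdorff dimension of $X$ is at least $s:=\log J/\log(1/\lambda)$.
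\end{lemma}

\begin{proof}
Put $\delta_k:=\lambda^k\delta_0$. We attach a point $x_w$ to each finite word $w$ in the alphabet $\{1,\dots,J\}$. The point of the empty word is arbitrary. If $w$ has length $k$, choose $x_{w1},\dots,x_{wJ}\in\overline B(x_w;\delta_k/2)$ at mutual distance at least $3\delta_{k+1}$.

Along an infinite word $\omega$ these points converge to a point $\pi(\omega)$. If $w$ is the initial segment of $\omega$ of length $k$, then
\[
d(\pi(\omega),x_w)\leq\sum_{i\geq k}\delta_i/2\leq\delta_k.
\]
So $\pi$ is continuous. Moreover, if $\omega$ and $\omega'$ first differ in the $m$th letter, then
\[
d(\pi(\omega),\pi(\omega'))\geq3\delta_m-2\delta_m=\delta_m.
\]

Let $\mu$ be the image under $\pi$ of the uniform product probability measure. It has no atoms. Let $E\subset X$ be a Borel set with $\delta_{k+1}\leq\diam(E)<\delta_k$. All words that $\pi$ sends into $E$ have the same first $k$ letters, and therefore
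\[
\mu(E)\leq J^{-k}=J(\delta_{k+1}/\delta_0)^s\leq J(\diam(E)/\delta_0)^s.
\]
It follows that $\mathcal H^s(X)>0$.
\end{proof}

Let $\eps,r,R>0$. We say that $X$ has the \textit{$(\eps,r,R)$-shadowing property} if, whenever
\[
x\in X,\qquad y\in C(x;R),\qquad d(x,y)\leq2\eps,
\]
there is a point $z\in C(x;r)$ with $d(y,z)\leq\eps$. This holds trivially if $r\geq R$. The next lemma is the main step of the paper. Note that $R$ is chosen before $r$.

\begin{lemma}\label{L:shadow}
Let $X$ be complete, $L$-bi-Lipschitz homogeneous, and of finite Hausdorff dimension. There exists $R>0$ such that, for every $r>0$, the $(\eps,r,R)$-shadowing property holds for arbitrarily small values of $\eps>0$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $R>0$ there are numbers $r(R)\in(0,R)$ and $\eps(R)>0$ such that the $(\eps,r(R),R)$-shadowing property fails for \emph{every} $0<\eps\leq\eps(R)$. Define a decreasing sequence by
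\[
R_1:=1,\qquad R_{j+1}:=r(R_j)/L^2.
\]
Fix an integer $J\geq2$ and put $\eps_J:=\min\{\eps(R_1),\dots,\eps(R_J)\}$. Let $x\in X$ and $0<\eps\leq\eps_J$ be arbitrary.

For each $j\leq J$, the failure of shadowing provides points $u_j\in X$ and $v_j\in C(u_j;R_j)$ such that $d(u_j,v_j)\leq2\eps$ and
\begin{equation}\label{E:far}
d(v_j,z)>\eps\qquad\text{for all } z\in C(u_j;L^2R_{j+1}).
\end{equation}
We now move all of these pairs to $x$. Choose an $L$-bi-Lipschitz homeomorphism $f_j$ of $X$ with $f_j(u_j)=x$, and set $y_j:=f_j(v_j)$. By \eqref{E:transport},
\[
y_j\in C(x;LR_j)\cap\overline B(x;2L\eps).
\]

Let $j<k\leq J$. Since $R_k\leq R_{j+1}$, we have $y_k\in C(x;LR_{j+1})$. Applying \eqref{E:transport} to $f_j^{-1}$ gives $f_j^{-1}(y_k)\in C(u_j;L^2R_{j+1})$. Hence \eqref{E:far} yields
\[
d(y_j,y_k)\geq L^{-1}d\big(v_j,f_j^{-1}(y_k)\big)>\eps/L.
\]

Thus $\overline B(x;2L\eps)$ contains $J$ points at mutual distance at least $\eps/L$, for every $x\in X$ and every $0<\eps\leq\eps_J$. Writing $\delta=4L\eps$, this is the hypothesis of Lemma~\ref{L:dimension} with $\lambda=1/(12L^2)$ and $\delta_0=4L\eps_J$. The Hausdorff dimension of $X$ is therefore at least
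\[
\frac{\log J}{\log(12L^2)}.
\]
Since $J$ is arbitrary and $L$ is fixed, this is a contradiction.
\end{proof}

\section{The Construction of Paths}\label{S:paths}

A \textit{string} of mesh at most $r$ consists of points $z_0,\dots,z_n$ and continua $F_1,\dots,F_n$, with $n\geq1$, such that
\[
z_{i-1},z_i\in F_i\quad\text{and}\quad\diam(F_i)\leq r\qquad(1\leq i\leq n).
\]
The union of the $F_i$ is a continuum, which we call the \textit{support} of the string. Shadowing converts chains into strings.

\begin{lemma}\label{L:string}
Assume that $X$ has the $(\eps,r,R)$-shadowing property, where $\eps\leq r$. Let $E\subset X$ be a continuum with $\diam(E)+4r\leq R$, and let $y_0,\dots,y_n$ be an $\eps$-chain in $E$ with $n\geq1$. Then there is a string $(z_i,F_i)$ of mesh at most $r$ such that
\[
z_0=y_0\quad\text{and}\quad d(z_i,y_i)\leq\eps\qquad(0\leq i\leq n).
\]
Its support has diameter at most $\diam(E)+4r$.
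\end{lemma}

\begin{proof}
Put $z_0:=y_0$. Suppose that $z_0,\dots,z_i$ and $F_1,\dots,F_i$ have been chosen, where $0\leq i<n$. The set
\[
E':=E\cup F_1\cup\dots\cup F_i
\]
is a continuum, because $z_0\in E$. Each $F_l$ has diameter at most $r$ and contains the point $z_l$, which is within $\eps\leq r$ of $E$. So $E'$ lies in the closed $2r$-neighborhood of $E$, and $\diam(E')\leq R$. Since $E'$ contains both $z_i$ and $y_{i+1}$, we have $y_{i+1}\in C(z_i;R)$. Also
\[
d(z_i,y_{i+1})\leq d(z_i,y_i)+d(y_i,y_{i+1})\leq2\eps.
\]
Shadowing now gives $z_{i+1}\in C(z_i;r)$ with $d(z_{i+1},y_{i+1})\leq\eps$. Let $F_{i+1}$ be a continuum of diameter at most $r$ containing $z_i$ and $z_{i+1}$. This completes the induction. The final assertion holds because every $F_l$ lies in the closed $2r$-neighborhood of $E$.
\end{proof}

We obtain paths by repeated refinement, as in the classical construction of paths in locally connected continua. The difference is that a refined string need not stay in the support of the previous one, or pass through its points.

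\begin{proof}[Proof of Theorem~\ref{T:paths}]
Let $R$ be given by Lemma~\ref{L:shadow} and set $R_0:=R/2$. Let $K$, $x$, and $\eta$ be as in the statement. We may assume that $\eta\leq R$. For $k\geq1$ put $r_k:=2^{-k-3}\eta$, so that $\sum_{k\geq1}r_k=\eta/8$. Choose $0<\eps_k\leq r_k$ for which the $(\eps_k,r_k,R)$-shadowing property holds.

Set $E_0:=K$. For each $k\geq1$ we construct a string of mesh at most $r_k$ that starts at $x$ and whose support $E_k$ satisfies
\[
\diam(E_k)\leq\diam(E_{k-1})+4r_k.
\]
At each stage the preceding inequalities give
\[
\diam(E_{k-1})+4r_k\leq R/2+\eta/2\leq R,
\]
so Lemma~\ref{L:string} is applicable to $\eps_k$-chains in $E_{k-1}$. Along with the $k$th string $z_0,\dots,z_n$ we choose a partition $0=t_0<\dots<t_n=1$. We then define a step function $\gamma_k:[0,1]\to X$ by
\[
\gamma_k(0):=z_0=x,\qquad \gamma_k(t):=z_i\quad\text{for } t_{i-1}<t\leq t_i.
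\]

For $k=1$, take an $\eps_1$-chain in $K$ that starts at $x$, has at least one step, and comes within $r_1$ of every point of $K$. Apply Lemma~\ref{L:string} to this chain and use any partition. The image of $\gamma_1$ is at Hausdorff distance at most $2r_1=\eta/8$ from $K$.

Suppose that the $k$th string $(z_i,F_i)$ and its partition are given. For each $i$, choose an $\eps_{k+1}$-chain in $F_i$ from $z_{i-1}$ to $z_i$, with $m_i\geq1$ steps, and divide $[t_{i-1},t_i]$ into $m_i$ equal intervals. Together these intervals form the next partition. The concatenated chains form an $\eps_{k+1}$-chain in $E_k$ starting at $x$, and Lemma~\ref{L:string} turns it into the next string. If $t_{i-1}<t\leq t_i$, then $\gamma_k(t)\in F_i$, while $\gamma_{k+1}(t)$ is within $\eps_{k+1}$ of a point of $F_i$. Consequently
\begin{equation}\label{E:cauchy}
d(\gamma_k(t),\gamma_{k+1}(t))\leq r_k+\eps_{k+1}\leq2r_k\qquad(0\leq t\leq1).
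\end{equation}

Since $X$ is complete, the functions $\gamma_k$ converge uniformly to a function $\gamma$ with $\gamma(0)=x$. Every $t\in[0,1]$ has a neighborhood on which $\gamma_k$ takes at most two values, and these are at distance at most $r_k$. The oscillation of $\gamma$ at $t$ is thus at most
\[
r_k+2\sup_{s}d(\gamma(s),\gamma_k(s)),
\]
which tends to zero. Hence $\gamma$ is continuous. Finally, \eqref{E:cauchy} gives $d(\gamma(t),\gamma_1(t))\leq\eta/4$ for all $t$. The image of $\gamma$ is therefore at Hausdorff distance at most $3\eta/8$ from $K$.
\end{proof}

\begin{lemma}\label{L:arc}
Let $X$ be a complete, uniformly bi-Lipschitz homogeneous space of finite Hausdorff dimension that contains a nondegenerate continuum. Then every point of $X$ lies on an arc.
\end{lemma}

\begin{proof}
Choose a nondegenerate continuum $K$ with $\diam(K)\leq R_0$. Apply Theorem~\ref{T:paths} with $\eta=\diam(K)/3$. The resulting path is not constant, so its image contains an arc. Homogeneity carries this arc through any prescribed point.
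\end{proof}

\section{Continua in the Plane}\label{S:plane}

We need three published results. The first is Bing's theorem \cite{Bing60}.

\begin{fact}\label{F:Bing}
A topologically homogeneous plane continuum that contains an arc is a Jordan curve.
\end{fact}

The second is \cite[Theorem 1.1 and Corollary 1.2]{Bishop}, which builds on \cite[Theorem E]{HM}.

\begin{fact}\label{F:Bishop}
A uniformly bi-Lipschitz homogeneous Jordan curve in $\R^2$ is a quasicircle, and it is the image of $\Sph^1$ under a quasihomogeneous homeomorphism.
\end{fact}

The third, from \cite{HO}, is used only for Corollary~\ref{C:compact}.

\begin{fact}\label{F:HO}
A topologically homogeneous compact subset of the plane is homeomorphic to $Y\times Z$, where $Y$ is a point, a circle, a pseudo-arc, or a circle of pseudo-arcs, and $Z$ is a finite set or a Cantor set.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{T:plane}]
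Assume $(a)$. By Lemma~\ref{L:uniform}, $X$ is uniformly bi-Lipschitz homogeneous. It is complete and has Hausdorff dimension at most $2$, so it contains an arc by Lemma~\ref{L:arc}. Fact~\ref{F:Bing} shows that $X$ is a Jordan curve. Fact~\ref{F:Bishop} then shows that $X$ is a quasicircle and that $(c)$ holds.

For $(c)\Rightarrow(b)$ we conjugate isometries, as in the proof of \cite[Theorem 2.1]{Freeman}. Let $h:\Sph^1\to X$ be quasihomogeneous with control function $\theta$. If $\varphi$ is a rotation and $a,b\in\Sph^1$ are distinct, then
\[
|h(\varphi(a))-h(\varphi(b))|\leq\theta(1)\,|h(a)-h(b)|.
\]
The maps $h\circ\varphi\circ h^{-1}$ thus form a transitive group of $\theta(1)$-bi-Lipschitz homeomorphisms of $X$. The implication $(b)\Rightarrow(a)$ is immediate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:compact}]
A bi-Lipschitz homeomorphism of $X$ sending $x$ to $y$ maps the component of $x$ onto the component of $y$. Hence all components are bi-Lipschitz equivalent, and each one is itself bi-Lipschitz homogeneous. If they are not points, they are quasicircles by Theorem~\ref{T:plane}. In that case the factor $Y$ in Fact~\ref{F:HO} is a circle.
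\end{proof}

\section{Proofs of the Remaining Results}\label{S:remains}

Part $(1)$ of the following fact is from \cite{KP}. Part $(2)$ follows from the classification in \cite{HR}; see also \cite{Bing60}.

\begin{fact}\label{F:topology}
$(1)$ A topologically homogeneous tree-like continuum is hereditarily indecomposable. $(2)$ A topologically homogeneous circle-like continuum that contains an arc is a circle or a solenoid.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{C:topology}]
Lemmas~\ref{L:uniform} and~\ref{L:arc} give $(a)$, since an arc is a decomposable continuum. Parts $(b)$ and $(c)$ follow from $(a)$ and Fact~\ref{F:topology}.

For $(d)$, suppose that $X=P\times Y$. Choose a nondegenerate continuum $K\subset P\times\{y\}$ with $\diam(K)\leq R_0$, and a point $(p,y)\in K$. Every path in $P$ is constant, so every path in $X$ starting at $(p,y)$ stays in the closed set $\{p\}\times Y$. This set does not contain $K$. Such paths therefore cannot approximate $K$, contrary to Theorem~\ref{T:paths}.
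\end{proof}

Following \cite{FLD}, we call $X$ \textit{quasi-invertible} if, for some $p\in X$, there is a homeomorphism $\sigma$ of $X\setminus\{p\}$ such that $d(\sigma(x),\sigma(y))$ is uniformly comparable to
\[
i_p(x,y):=\frac{d(x,y)}{d(x,p)\,d(y,p)}.
\]
For unbounded $X$, the \textit{metric inversion} $X_p^*$ is the set $(X\setminus\{p\})\cup\{\infty\}$ with a distance comparable to $i_p$, where $i_p(x,\infty):=1/d(x,p)$. The next two facts are \cite[Theorem 2.7]{Freeman} and \cite[Theorem 1.8]{FLD}, numbered as in the arXiv versions.

\begin{fact}\label{F:QSS}
Let $X$ be unbounded, proper, and connected, and let both $X$ and $X^*_p$ be uniformly bi-Lipschitz homogeneous. Then there are $x_0\in X$ and $M\geq1$ such that, for every $s\geq1$, some $M$-bi-Lipschitz homeomorphism $(X,sd)\to(X,d)$ fixes $x_0$.
\end{fact}

\begin{fact}\label{F:FLD}
An unbounded, locally compact, uniformly bi-Lipschitz homogeneous, quasi-invertible space that contains a nondegenerate curve satisfies all of the conclusions of Corollary~\ref{C:invert}.
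\end{fact}

\begin{proof}[Proof of Corollary~\ref{C:invert}]
Let $X$ be $L$-bi-Lipschitz homogeneous. The map $\sigma$ extends by continuity to a bi-Lipschitz homeomorphism $X_p^*\to X$, so Fact~\ref{F:QSS} applies. For $0<\delta\leq1$, every ball $\overline B(x;\delta)$ with the distance $d/\delta$ therefore admits an $LM$-bi-Lipschitz embedding into the compact ball $\overline B(x_0;LM)$. Hence there is a number $N$ such that every ball of radius $\delta\leq1$ is covered by $N$ balls of radius $\delta/2$. In particular, $X$ has finite Hausdorff dimension.

The one-point compactification of $X$ is a nondegenerate continuum. Its small subcontinua through a point of $X$ lie in $X$. By Lemma~\ref{L:arc}, $X$ contains an arc, and Fact~\ref{F:FLD} completes the proof.
\end{proof}

We finish by showing that some restriction on dimension is necessary. The remetrization below is a weighted form of the supremum distance used in \cite{Freeman}. We recall the statement that homogeneous compacta can be made Lipschitz homogeneous from work of Hohti and Junnila, and claim no originality for it.

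\begin{example}\label{X:remetrize}
Every topologically homogeneous continuum has a compatible distance in which it is $4$-bi-Lipschitz homogeneous. In particular the pseudo-arc has such distances, and all of them have infinite Hausdorff dimension.
\end{example}

\begin{proof}
Let $(X,d)$ be a homogeneous continuum, let $G$ be its homeomorphism group with the topology of uniform convergence, and fix $x_0\in X$. By Effros's theorem \cite{Effros}, the map $g\mapsto g(x_0)$ is an open surjection $G\to X$. A continuous open surjection from a completely metrizable space onto a compact metric space maps some compact subset onto the target \cite{Michael}. So there is a compact set $F\subset G$ with $\{f(x_0):f\in F\}=X$. After enlarging $F$, we may assume that $\id\in F$ and $F=F^{-1}$.

Write $F^n$ for the set of $n$-fold compositions of elements of $F$, with $F^0:=\{\id\}$, and define
\[
d'(x,y):=\sum_{n=0}^\infty2^{-n}\max_{g\in F^n}d(g(x),g(y)).
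\]
Each $F^n$ is compact, hence equicontinuous, and the series converges uniformly. Thus $d'$ is a continuous distance with $d'\geq d$, and it induces the topology of $X$. For $f\in F$, shifting the index of summation gives $d'(f(x),f(y))\leq2d'(x,y)$. Since $F=F^{-1}$, every element of $F$ is $2$-bi-Lipschitz for $d'$. Any point of $X$ is sent to any other by a map $g\circ f^{-1}$ with $f,g\in F$, which proves the first assertion.

The pseudo-arc is homogeneous \cite{Bing48} and contains no arc. The second assertion now follows from Corollary~\ref{C:topology}$(a)$.
\end{proof}

\end{document}
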